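# Torsion in the Grothendieck ring of varieties, and non-separatedness of the dimension filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every field the Grothendieck ring of varieties has additive torsion of every order. In characteristic zero we prove that $\mathbb L-1$ is a zero divisor. We also prove that the localized Grothendieck ring injects neither into the Grothendieck ring of stacks nor into the completion used in motivic integration. The new relations come from isomorphisms between algebraic tori.

## 1. Introduction

Let $k$ be a field, $K_0(\mathrm{Var}_k)$ the Grothendieck ring of varieties, and $\mathbb L=[\mathbb A^1]$. There are natural maps

$$K_0(\mathrm{Var}_k)\longrightarrow \mathcal M_k\longrightarrow K_0(\mathrm{Stck}_k)\longrightarrow \widehat{\mathcal M}_k .$$

Here $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. The Grothendieck ring of stacks $K_0(\mathrm{Stck}_k)$ is obtained by also inverting every $\mathbb L^n-1$ [Ek]. Let $F_d\subset \mathcal M_k$ be spanned by the classes $[X]\mathbb L^{-i}$ with $\dim X-i\le d$. Then $\widehat{\mathcal M}_k=\varprojlim \mathcal M_k/F_{-d}$ is Kontsevich's completion, in which motivic integrals take their values.

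Nanavaty [Na] lifted the Gillet–Soulé measure [GS], which has values in integral Chow motives, to Zakharevich's K-theory spectrum of varieties [Za]. The purpose of such lifts is to find out what the K-groups of varieties contain. Two basic questions have been open already in degree zero.

1. Does $K_0(\mathrm{Var}_k)$ have torsion?
2. Is $\mathcal M_k\to\widehat{\mathcal M}_k$ injective? Equivalently, is the dimension filtration separated?

**Previous results.** In characteristic zero, $K_0(\mathrm{Var}_k)/(\mathbb L)$ is a free abelian group (Larsen–Lunts [LL]). Poonen [Po] found zero divisors by using non-isomorphic abelian varieties with isomorphic squares. Ekedahl [Ek] extended this to $\widehat{\mathcal M}_k$. By [LL], the differences of abelian varieties in these examples have infinite order in $K_0(\mathrm{Var}_k)$. To my knowledge no torsion element was known over any field.

The second question goes back to the beginnings of motivic integration; see [DL, CNS]. Ekedahl [Ek, §1] raised the related question of the kernel of the map to $K_0(\mathrm{Stck}_k)$. Borisov [Bor] proved that $\mathbb L$ is a zero divisor, so the first of the three arrows is not injective. His relation also involved factors $\mathbb L\pm1$, but Martin [Ma] showed that they can be removed. To my knowledge the injectivity of the second arrow, and of $\mathcal M_k\to\widehat{\mathcal M}_k$, has remained open.

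**New results.**

**Theorem A.** *Let $k$ be any field. Every finite abelian group embeds in the additive group of $K_0(\mathrm{Var}_k)$. The same holds for $\mathcal M_k$ and $K_0(\mathrm{Stck}_k)$, and for $\widehat{\mathcal M}_k$ if $\operatorname{char}k=0$.*

*For example, let $E=\mathbb C/\mathbb Z[\sqrt{-5}]$ and $E'=\mathbb C/(2\mathbb Z+(1+\sqrt{-5})\mathbb Z)$. Then*
$$\mathbb L(\mathbb L-1)^2\,([E]-[E'])\in K_0(\mathrm{Var}_{\mathbb C})$$
*has order exactly $2$.*

**Theorem B.** *Let $\operatorname{char}k=0$. Let $E$ be an elliptic curve over $k$ with a rational point of order $6$, generating a subgroup $C_6$. Let $C_2,C_3\subset C_6$ be the subgroups of order $2$ and $3$, and put*
$$\delta=[E]-[E/C_2]-[E/C_3]+[E/C_6].$$

1. *$\mathbb L(\mathbb L-1)^2\,\delta=0$ in $K_0(\mathrm{Var}_k)$.*
2. *If $E_{\bar k}$ has no complex multiplication, then $\delta\neq0$ in $\mathcal M_k$.*

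*The curve $y^2=x^3+x^2-x$ satisfies all these hypotheses. Consequently, over every field of characteristic zero:*

- *$\mathbb L-1$ is a zero divisor in $K_0(\mathrm{Var}_k)$ and in $\mathcal M_k$;*
- *the maps $\mathcal M_k\to K_0(\mathrm{Stck}_k)$ and $\mathcal M_k\to\widehat{\mathcal M}_k$ are not injective;*
- *the Gillet–Soulé measure with integer coefficients is not injective on $\mathcal M_k$.*

The phenomenon behind both theorems is that the class of a finite étale cover in $\widehat{\mathcal M}_k$ depends only on its integral permutation representation.

**Theorem C.** *For every finite group $G$ there is a monic polynomial $h_G\in\mathbb Z[t]$ with the following property. Let $S,S'$ be finite $G$-sets with $\mathbb Z[S]\cong\mathbb Z[S']$ as $G$-modules. Then for every $G$-torsor $P\to B$ of varieties over any field $k$,*
$$h_G(\mathbb L)\big([(P\times S)/G]-[(P\times S')/G]\big)=0\quad\text{in }K_0(\mathrm{Var}_k).$$

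Theorem B is proved in §§2–4, Theorem C in §5, and Theorem A in §§6–7. We do not settle the second question in positive characteristic.

**Sources of the ideas.** Rökaeus [Rö] expressed classes of quasi-trivial tori through the Burnside ring. The relation between permutation representations and L-equivalence is discussed in [LSZ]. The invariant of §4 is a Hodge-theoretic variant of the Witt-type motivic class of [BSY]. The use of ideal classes and integral Hodge structures in §7 follows [Po, Ek, Ef].

**Conventions.** Varieties are quasi-projective, which does not change the Grothendieck ring. We use Bittner's theorem [Bi]: in characteristic zero, $K_0(\mathrm{Var}_k)$ is the abelian group generated by smooth projective varieties, subject to $[\emptyset]=0$ and
$$[\mathrm{Bl}_ZX]-[D]=[X]-[Z],$$
where $Z\subset X$ is smooth and $D$ is the exceptional divisor.

Any equation in $K_0(\mathrm{Var}_k)$ already holds over a finitely generated subfield of $k$. In characteristic zero that subfield embeds in $\mathbb C$. We call this the *Lefschetz principle*. It applies to the conditions $x=0$ and $x\in F_d$ in $\mathcal M_k$.

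## 2. Twisting by a torsor

Let $G$ be a finite group and $\Omega(G)$ its Burnside ring, the Grothendieck ring of finite $G$-sets. We regard $\Omega(G)[t]$ as the Grothendieck ring of finite $\mathbb N$-graded $G$-sets. For a subgroup $H$, counting $H$-fixed points defines a ring homomorphism
$$\varphi_H:\Omega(G)[t]\to\mathbb Z[t],$$
the *mark* at $H$. By Burnside's theorem, an element is determined by its marks.

Fix a $G$-torsor $P\to B$. For a $G$-variety $W$ put
$$\{W\}=[(P\times W)/G]\in K_0(\mathrm{Var}_B).$$
This is additive over $G$-stable stratifications and multiplicative on products. A linear representation $V$ of dimension $r$ twists to a vector bundle on $B$, which is Zariski locally trivial. Hence
$$\{V\}=\mathbb L^r,\qquad \{\mathbb P(V)\}=1+\mathbb L+\dots+\mathbb L^{r-1}.\tag{2.1}$$
Let $\mathrm{ev}:\Omega(G)[t]\to K_0(\mathrm{Var}_B)$ be the ring homomorphism with $[S]\mapsto\{S\}$ and $t\mapsto\mathbb L$.

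Let $G'\subset G$ have index two, and put $q=[G/G']$. For a $G$-variety or graded $G$-set $W$, let $NW$ be $W\times W$ with the action
$$g(x,y)=(gx,gy)\ \ (g\in G'),\qquad g(x,y)=(gy,gx)\ \ (g\notin G').$$

**Lemma 2.1.** *The operation $N$ extends uniquely to $\Omega(G)[t]$ so that*
$$N(x+y)=Nx+Ny+qxy.\tag{2.2}$$
*If $\{W\}=\mathrm{ev}(x)$, then $\{NW\}=\mathrm{ev}(Nx)$. Moreover*
$$\varphi_H(Nx)(t)=\begin{cases}\varphi_H(x)(t)^2&\text{if }H\subset G',\\ \varphi_{H\cap G'}(x)(t^2)&\text{otherwise.}\end{cases}$$

*Proof.* For a commutative ring $R$ and $q\in R$, the rule
$$(x,u)*(y,v)=(x+y,\ u+v+qxy)$$
makes $R\times R$ an abelian group. The map $W\mapsto([W],[NW])$ takes disjoint unions of graded $G$-sets to this operation. So it extends to the Grothendieck group, which gives (2.2).

For a $B$-variety $X$ put $NX=(X\times_BX\times_BP/G')/(\mathbb Z/2)$. The involution exchanges the two copies of $X$ and the two sheets of $P/G'\to B$. The same argument, applied to decompositions into a closed subset and its complement, extends $N$ to $K_0(\mathrm{Var}_B)$ with the rule (2.2). By construction $N\{W\}=\{NW\}$.

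For a $G$-set $S$ we have $N(S\times\mathbb A^i)=NS\times N\mathbb A^i$, and $N\mathbb A^i$ is a representation of dimension $2i$. By (2.1), $N$ commutes with $\mathrm{ev}$ on the elements $[S]t^i$. By (2.2) it commutes with $\mathrm{ev}$ everywhere.

Finally, let $W$ be a graded $G$-set. The formula for $H\subset G'$ is clear. Otherwise choose $g\in H\setminus G'$. The $H$-fixed points of $NW$ are the pairs $(x,gx)$ with $x$ fixed by $H\cap G'$, and such a pair has degree $2\deg x$. Both formulas extend to virtual elements by (2.2). ∎

## 3. An identity for the dihedral group of order 12

In this section $\operatorname{char}k=0$ and $G=S_3\times\langle z\rangle$, with $z$ of order two. Put $r=(123)$ and $s=(12)$. The subgroups of index two are
$$H_0=\langle r,z\rangle,\qquad H_1=\langle r,s\rangle,\qquad H_2=\langle r,sz\rangle .$$
Let $q_i=[G/H_i]$, and let $N_i$ be the operation of Lemma 2.1 for $H_i$. Let $c=[G/\langle s,z\rangle]$ be the class of $\{1,2,3\}$. Inspecting stabilizers gives
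$$q_0q_1=q_1q_2,\qquad c^2=c+cq_0,\qquad N_1c=c+cq_2.\tag{3.1}$$

Define
$$\theta=(1-c)(2-q_0-q_1-q_2+q_1q_2)\in\Omega(G).$$
The second factor has mark $2$ at subgroups that surject onto $G/\langle r\rangle$, and mark $0$ at all others. The subgroups that surject are $G$ and the conjugates of $\langle s,z\rangle$, and $1-c$ has mark $0$ at the latter. Thus
$$\varphi_G(\theta)=2,\qquad\varphi_H(\theta)=0\quad(H\ne G).\tag{3.2}$$

**Proposition 3.1.** *For every $G$-torsor $P\to B$ we have $\mathbb L(\mathbb L-1)^2\,\mathrm{ev}(\theta)=0$.*

*Proof.* Let $T_1=\mathbb G_m^3/\mathbb G_m$, where $S_3$ permutes the coordinates and $z$ acts by inversion. Let $T_2$ be the same torus, with the action precomposed with the automorphism of $G$ that fixes $r,z$ and sends $s$ to $sz$.

*Step 1: $N_0T_1\cong T_1\times T_2$ as $G$-varieties.*

Let $\omega$ be a primitive cube root of unity. Identify the cocharacter lattice $\mathbb Z^3/\mathbb Z(1,1,1)$ with $\mathbb Z[\omega]$ by $e_i\mapsto\omega^i$. For both tori, $r$ acts by $\omega$ and $z$ by $-1$. The element $s$ acts by $x\mapsto\bar x$ for $T_1$, and by $x\mapsto-\bar x$ for $T_2$.

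The lattice of $N_0T_1$ is $\mathbb Z[\omega]^2$. There $r,z$ act by the same scalars, and $s(x,y)=(\bar y,\bar x)$. Put $v_1=(\omega,\bar\omega)$ and $v_2=(1,-1)$. These form a $\mathbb Z[\omega]$-basis, since their determinant is $-\omega-\bar\omega=1$. They satisfy $sv_1=v_1$ and $sv_2=-v_2$. This gives the isomorphism.

*Step 2: $\{T_i\}=\mathrm{ev}(\tau_i)$ for $i=1,2$, where*
$$\tau_i=t^2-(1-c)(1-q_i)\,t+1-c\,(q_1+q_2-q_1q_2).\tag{3.3}$$

Stratify $T_1$ by the coincidences among the coordinates $(x_1:x_2:x_3)$.

- The locus where all three are equal is a point. It contributes $1$.
- On the locus $x_i=x_j\ne x_l$ use the coordinate $y=x_l/x_i$. The union of these three loci is $\{1,2,3\}\times(\mathbb P^1\setminus\{0,1,\infty\})$. On the second factor $S_3$ acts trivially and $z$ acts by $y\mapsto 1/y$. By (2.1) this stratum contributes $c(t-q_1)$.
- For the locus of distinct coordinates, let $p_1,p_2,p_3\in\mathbb P(k^3/k(1,1,1))$ be the images of the basis vectors. Let $U$ be their complement, with $z$ acting trivially. Then $\{U\}=\mathrm{ev}(u)$, where $u=t+1-c$. Given distinct $x_i$, let $\mu$ be the projective isomorphism with $\mu(x_i)=p_i$. The map $x\mapsto(\mu(0),\mu(\infty))$ identifies the stratum with $U\times U$ minus the diagonal. Under this identification $S_3$ acts diagonally and $z$ exchanges the factors. By Lemma 2.1 the stratum contributes $N_1u-u$.

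By (2.2),
$$t^2+q_1t+1=N_1(t+1)=N_1u+N_1c+q_1cu.$$
By (3.1), $N_1c=c+cq_2$ and $q_1cu=cq_1t-cq_1q_2$. Substituting these into $1+c(t-q_1)+N_1u-u$ gives $\tau_1$. The automorphism defining $T_2$ fixes $c$ and exchanges $q_1$ and $q_2$, which gives $\tau_2$.

*Step 3: $N_0\tau_1-\tau_1\tau_2=t(t-1)^2\theta$ in $\Omega(G)[t]$.*

We compare marks, using Lemma 2.1. If $H\subset H_0$, then $\varphi_H(q_1)=\varphi_H(q_2)$. Hence $\varphi_H(\tau_1)=\varphi_H(\tau_2)$, and the left side has mark zero. For the other subgroups, (3.3) gives the following table.

| $H$ | $\varphi_H(\tau_1)$ | $\varphi_H(\tau_2)$ | $H\cap H_0$ | $\varphi_H(N_0\tau_1)$ |
|---|---|---|---|---|
| $\langle s\rangle$ | $t^2-1$ | $t^2-1$ | $1$ | $(t^2-1)^2$ |
| $\langle s,z\rangle$ | $t^2+1$ | $t^2+1$ | $\langle z\rangle$ | $(t^2+1)^2$ |
| $H_1$ | $t^2+t+1$ | $t^2-t+1$ | $\langle r\rangle$ | $t^4+t^2+1$ |
| $G$ | $t^2-t+1$ | $t^2-t+1$ | $H_0$ | $t^4-t^2+1$ |

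The two remaining conjugacy classes are $\langle sz\rangle$ and $H_2$. They give the first and third rows with $\tau_1$ and $\tau_2$ exchanged. So the left side has mark zero at every proper subgroup. At $G$ its mark is
$$t^4-t^2+1-(t^2-t+1)^2=2t(t-1)^2 .$$
By (3.2) this proves Step 3.

Steps 1 and 2 and Lemma 2.1 give $\mathrm{ev}(N_0\tau_1-\tau_1\tau_2)=0$, and the proposition follows. ∎

**Proof of Theorem B(1).** Let $z$ and $r$ act on $E$ by translation by generators of $C_2$ and $C_3$, and let $s$ act by $-1$. This is an action of $G$ in which $H_0$ acts as $C_6$. For a $G$-variety $Y$, let $\theta(Y)\in K_0(\mathrm{Var}_k)$ be the image of $\theta$ under the additive map $[S]\mapsto[(Y\times S)/G]$. In characteristic zero, $\theta(Y)$ is additive over $G$-stable stratifications of $Y$.

Expanding the definition gives
$$\theta=-\big([G/1]-[G/\langle z\rangle]-[G/\langle r\rangle]+[G/H_0]\big)+\big(2-q_1-q_2-2c+cq_1+cq_2\big).$$
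The second bracket is a combination of classes $[G/H]$ with $H\not\subset H_0$, and its coefficients sum to zero. For such $H$, the curve $E/H$ has genus zero and a rational point, so it is $\mathbb P^1$. Therefore $\theta(E)=-\delta$.

Let $\Sigma\subset E$ be the finite set of points with nontrivial stabilizer. Such a stabilizer meets $H_0$ trivially. It therefore has order two, and its generator maps to a transposition in $S_3$. This defines a $G$-map $\Sigma\to G/\langle s,z\rangle$. If $\Sigma_0$ is the fibre over the base point, then
$$(\Sigma\times S)/G=(\Sigma_0\times S)/\langle s,z\rangle .$$
By (3.2), $\theta$ restricts to zero in $\Omega(\langle s,z\rangle)$. Hence $\theta(\Sigma)=0$, and $\theta(E\setminus\Sigma)=-\delta$. Now apply Proposition 3.1 to $P=E\setminus\Sigma$ and forget the map to $B$. ∎

## 4. An invariant with values in the Witt group of $\mathbb Q$

Fix a complex elliptic curve $E$ without complex multiplication. Put $V=H^1(E,\mathbb Q)$, and choose a basis $e_1,e_2$ with $\int_Ee_1\cup e_2=1$. Write $\mathrm{Hom}_{\mathrm{HS}}$ for morphisms of Hodge structures. For a smooth projective complex variety $X$ define
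$$\Psi(X)=\bigoplus_j\mathrm{Hom}_{\mathrm{HS}}\big(V(-j),H^{2j+1}(X,\mathbb Q)\big),\qquad b_X(f,g)=\int_Xf(e_1)\cup g(e_2).$$

The pairing $(u,v)\mapsto\int_Xf(u)\cup g(v)$ is a morphism of Hodge structures $V\otimes V\to\mathbb Q(-1)$. Since $\mathrm{End}_{\mathrm{HS}}(V)=\mathbb Q$, it is a multiple of the cup product on $V$, and so it is alternating. Odd cohomology classes anticommute, so $b_X$ is symmetric. It is nondegenerate by Poincaré duality and the semisimplicity of polarizable rational Hodge structures. Let $w(X)$ be the class of $(\Psi(X),b_X)$ in the Witt group $W(\mathbb Q)$.

**Proposition 4.1.** *The invariant $w$ extends to a group homomorphism $w:K_0(\mathrm{Var}_{\mathbb C})\to W(\mathbb Q)$, and $w(\mathbb Lx)=-w(x)$.*

*Proof.* We start with a fact about forms. Let $(U,b)$ be a nondegenerate symmetric form. Consider a symmetric form on a sum $U_0\oplus\dots\oplus U_m$ of copies of $U$. Suppose that it pairs $U_i$ with $U_j$ by zero when $i+j<m$, and by $b$ when $i+j=m$. Then it is nondegenerate. The subspace $I=\bigoplus_{i<m/2}U_i$ is totally isotropic, and $I^\perp=\bigoplus_{i\le m/2}U_i$. The Witt class of the form is that of $I^\perp/I$. So it equals $[U,b]$ if $m$ is even, and $0$ if $m$ is odd.

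The invariant $w$ is additive on disjoint unions. Let $\widetilde X$ be the blowup of $X$ along a smooth connected $Z$ of codimension $d\ge1$. Let $\iota:D\to\widetilde X$ be the exceptional divisor, $\pi:D\to Z$ the projection, and $\xi=c_1(\mathcal O_D(1))$. Put $\epsilon=1$ if $d$ is odd and $\epsilon=0$ if $d$ is even.

We have
$$\Psi(D)=\bigoplus_{i=0}^{d-1}\xi^i\pi^*\Psi(Z).$$
Since $\pi_*\xi^i=0$ for $i<d-1$ and $\pi_*\xi^{d-1}=1$, the fact above gives $w(D)=\epsilon\,w(Z)$.

Similarly,
$$\Psi(\widetilde X)=\Psi(X)\oplus\bigoplus_{i=0}^{d-2}\iota_*\big(\xi^i\pi^*\Psi(Z)\big).$$
By the projection formula, the first summand carries the form $b_X$ and is orthogonal to the others. On the others,
$$\int_{\widetilde X}\iota_*(\xi^i\pi^*\alpha)\cup\iota_*(\xi^j\pi^*\beta)=-\int_D\xi^{i+j+1}\pi^*(\alpha\cup\beta).$$
The fact, applied with $m=d-2$ and $b=-b_Z$, gives $w(\widetilde X)=w(X)-(1-\epsilon)w(Z)$. Thus
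$$w(\widetilde X)-w(D)=w(X)-w(Z),$$
and Bittner's theorem applies.

The projective bundle computation also gives $w(X\times\mathbb P^1)=0$. This says that $w(\mathbb L[X])=-w(X)$. ∎

**End of the proof of Theorem B.** For (2) we may assume $k=\mathbb C$, by the Lefschetz principle. If $\phi:E'\to E$ is an isogeny of degree $d$, then $\Psi(E')=\mathbb Q\phi^*$ and $b_{E'}(\phi^*,\phi^*)=d$. Applying this to the dual isogenies $E/C_d\to E$ gives
$$w(\delta)=\langle1,6\rangle-\langle2,3\rangle .$$

The form $\langle1,6\rangle$ represents $1$. The form $\langle2,3\rangle$ does not: in an integer solution of $2a^2+3b^2=c^2$, reduction modulo $3$ shows that $3$ divides $a$ and $c$, and then also $b$. By Witt cancellation $w(\delta)\ne0$. Hence $\mathbb L^n\delta\ne0$ for all $n$, which proves (2).

On $y^2=x^3+x^2-x$, the point $(0,0)$ has order two and $(1,1)$ has order three. The $j$-invariant $2^{14}/5$ is not an integer, so the curve has no complex multiplication.

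For this curve $\delta\ne0$ and $(\mathbb L-1)^2\delta=0$ in $\mathcal M_k$. The same two statements hold for $\mathbb L\delta$ in $K_0(\mathrm{Var}_k)$. So $\mathbb L-1$ is a zero divisor in both rings, and $\delta$ maps to zero in $K_0(\mathrm{Stck}_k)$ and $\widehat{\mathcal M}_k$. Explicitly,
$$\delta=(2\mathbb L^{-1}-\mathbb L^{-2})^n\,\delta\in F_{1-n}\qquad\text{for all }n\ge 0 .$$

Finally, let $\phi_d:E\to E/C_d$ be the quotient maps. The map $(\phi_2,\phi_3):E\to E/C_2\times E/C_3$ has cokernel $E/C_6$. It has the retraction $(x,y)\mapsto\hat\phi_3(y)-\hat\phi_2(x)$. Therefore
$$E\times E/C_6\cong E/C_2\times E/C_3.$$
The integral Chow motive of an elliptic curve is $\mathbf 1\oplus h_1\oplus\mathbb L$, and homomorphisms of elliptic curves act additively on $h_1$. So $E\sqcup E/C_6$ and $E/C_2\sqcup E/C_3$ have isomorphic integral Chow motives. The Gillet–Soulé measure therefore kills $\delta$. ∎

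## 5. Permutation lattices

From now on the characteristic is arbitrary. We use the notation of §2. The next lemma is a form of Rökaeus's formula [Rö].

**Lemma 5.1.** *For a finite $G$-set $S$ there is an element $\lambda_S\in\Omega(G)[t]$, independent of $k$ and $P$, such that*
$$\{\mathbb G_m^S\}=\mathrm{ev}(\lambda_S),\qquad\varphi_H(\lambda_S)=\prod_{O}(t^{|O|}-1),$$
*where $O$ runs over the $H$-orbits in $S$.*

*Proof.* We use induction on $|S|$, for all groups at once. Stratify $\mathbb A^S=\bigsqcup_{R\subset S}\mathbb G_m^R$ by the support of a vector. Let $G_R$ be the stabilizer of the subset $R$, and regard $R$ as a $G_R$-set. Define
$$\lambda_S=t^{|S|}-\sum_R\mathrm{Ind}_{G_R}^G\lambda_R ,$$
where $R$ runs over representatives of the $G$-orbits of proper subsets.

The first formula follows from (2.1) and the induction hypothesis for the torsors $P\to P/G_R$. For the second, the induction hypothesis gives
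$$\varphi_H(\lambda_S)=t^{|S|}-\sum_{\substack{R\subsetneq S\\ H\text{-stable}}}\ \prod_{O\subset R}(t^{|O|}-1).$$
Now expand $t^{|S|}=\prod_O\big((t^{|O|}-1)+1\big)$. ∎

Let $J\subset\Omega(G)$ be the set of differences $[S]-[S']$ with $\mathbb Z[S]\cong\mathbb Z[S']$. It is an ideal.

**Proof of Theorem C.** Put $\sigma_S(u)=\sum_{m\ge0}[\mathrm{Sym}^mS]u^m$. Its mark at $H$ is $\prod_O(1-u^{|O|})^{-1}$. Comparing marks, with $n=|S|$, we get
$$\lambda_S=t^n\,\sigma_S(t^{-1})^{-1}=t^n-[S]\,t^{n-1}+\cdots .$$

Suppose $\mathbb Z[S]\cong\mathbb Z[S']$. Since $\mathbb Z[\mathrm{Sym}^mS]=\mathrm{Sym}^m\mathbb Z[S]$, the series $\sigma_S$ and $\sigma_{S'}$ are congruent modulo $J$. So are their inverses. Hence
$$\lambda_{S'}-\lambda_S=([S]-[S'])\,t^{n-1}+(\text{lower terms with coefficients in }J).$$
On the other hand $\mathbb G_m^S\cong\mathbb G_m^{S'}$ as $G$-varieties. So this polynomial lies in the kernel of $\mathrm{ev}$.

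Choose generators $j_1,\dots,j_r$ of the finitely generated abelian group $J$. Apply the above to each of them, and multiply by powers of $t$ to reach a common degree $M$. We obtain relations
$$\mathbb L^M\,\mathrm{ev}(j_i)=\sum_lp_{il}(\mathbb L)\,\mathrm{ev}(j_l),$$
where the $p_{il}\in\mathbb Z[t]$ have degree less than $M$ and do not depend on $k$ or $P$. The polynomial
$$h_G=\det\big(t^MI-(p_{il})\big)$$
is monic. Multiplying the relations by the adjugate matrix shows that $h_G(\mathbb L)$ kills $\mathrm{ev}(J)$. ∎

The following lemma supplies elements of $J$.

**Lemma 5.2.** *Let $\ell_1\ne\ell_2$ be primes. For $i=1,2$, let $S_i,S_i'$ be finite $G$-sets whose permutation modules over $\mathbb Z[1/\ell_i]$ are isomorphic. Then $([S_1]-[S_1'])([S_2]-[S_2'])\in J$.*

*Proof.* Clearing denominators gives $G$-maps $\mathbb Z[S_i]\to\mathbb Z[S_i']$ that become isomorphisms after inverting $\ell_i$. The tensor product of these two-term complexes is
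$$0\to\mathbb Z[S_1\times S_2]\to\mathbb Z[S_1'\times S_2]\oplus\mathbb Z[S_1\times S_2']\to\mathbb Z[S_1'\times S_2']\to0 .$$
It is exact after inverting $\ell_1$, and also after inverting $\ell_2$. So it is exact.

For finite $G$-sets $R,R'$ we have $\mathrm{Ext}^1_{\mathbb ZG}(\mathbb Z[R],\mathbb Z[R'])=H^1(G,\mathbb Z[R\times R'])$. By Shapiro's lemma this is a sum of groups $\mathrm{Hom}(H,\mathbb Z)=0$. Hence the sequence splits, which proves the lemma. ∎

## 6. Torsion from complex multiplication

Let $K$ be a number field or a finite field, and let $A$ be an abelian variety over $K$. Suppose that the ring of integers $\mathcal O$ of a number field of degree $2\dim A$ acts on $A$ over $K$. For a nonzero ideal $\mathfrak a\subset\mathcal O$, Serre's tensor construction gives
$$A_{\mathfrak a}=\mathfrak a^{-1}\otimes_{\mathcal O}A=A/A[\mathfrak a].$$
Its isomorphism class depends only on the ideal class of $\mathfrak a$. The group scheme $A[\mathfrak a]$ has order $|\mathcal O/\mathfrak a|$.

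**Proposition 6.1.** *There are an integer $m\ge0$ and a monic polynomial $h\in\mathbb Z[t]$ such that*
$$h(\mathbb L)\big([A^m\times A_{\mathfrak a}]-[A^{m+1}]\big)$$
*has finite order in $K_0(\mathrm{Var}_K)$.*

*Proof.* Put $a=[A]$ and $b=[A_{\mathfrak a}]$. Let $e$ be the order of the class of $\mathfrak a$. Steinitz's theorem gives $(\mathfrak a^{-1})^{\oplus e}\cong\mathcal O^{\oplus e}$, so
$$a^e=b^e.\tag{6.1}$$

By Chebotarev's theorem, the class of $\mathfrak a$ contains infinitely many primes of degree one. Let $\mathfrak l$ be one of them, with residue field $\mathbb F_\ell$ and $\ell\ne\operatorname{char}K$.

The group $\Gamma_\ell=\mathbb F_\ell^2\rtimes\mathbb F_\ell^\times$ acts on $\Pi=\mathbb F_\ell^2$ by translations and homotheties. It also acts on $\Pi/C$ for each of the $\ell+1$ lines $C$ through the origin. Put
$$\theta_\ell=[\Pi]+\ell-\sum_C[\Pi/C]\in\Omega(\Gamma_\ell).$$

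Let $\Lambda=\mathbb Z[1/\ell]$. Each of the modules $\Lambda[\Pi]$ and $\Lambda[\Pi/C]$ is the direct sum of a trivial module $\Lambda$ and its augmentation kernel, which we denote by a subscript $0$. The natural map
$$\Lambda[\Pi]_0\to\bigoplus_C\Lambda[\Pi/C]_0$$
is an isomorphism. Indeed, this can be checked after adjoining the $\ell$-th roots of unity, and every nontrivial character of $\Pi$ is trivial on exactly one line. Thus the positive and negative parts of $\theta_\ell$ have isomorphic permutation modules over $\Lambda$.

Put $P_\ell=A^2\times(A[\mathfrak l]\setminus0)$. A geometric point $(x,y)$ of $P_\ell$ defines a bijection
$$(v_1,v_2)\mapsto x+(v_1y,v_2y)$$
from $\Pi$ to the fibre of $A^2\to A_{\mathfrak l}^2$ through $x$. Precomposition makes $P_\ell\to A_{\mathfrak l}^2$ a $\Gamma_\ell$-torsor. The twist of $\Pi$ by this torsor is $A^2$. The twist of $\Pi/C$ is $A^2/(C\otimes A[\mathfrak l])$. This is isomorphic to $A\times A_{\mathfrak l}$, because $\mathrm{SL}_2(\mathbb Z)$ acts on $A^2$ and permutes the lines $C$ transitively. So the image of $\mathrm{ev}(\theta_\ell)$ in $K_0(\mathrm{Var}_K)$ is
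$$a^2+\ell b^2-(\ell+1)ab=(a-b)(a-\ell b).$$

Choose two such primes, with residue characteristics $\ell_1\ne\ell_2$. Take $G=\Gamma_{\ell_1}\times\Gamma_{\ell_2}$ and $P=P_{\ell_1}\times P_{\ell_2}$. By Lemma 5.2, $\theta_{\ell_1}\theta_{\ell_2}\in J$. Theorem C, with $h=h_G$, gives
$$h(\mathbb L)\,(a-b)^2(a-\ell_1b)(a-\ell_2b)=0.\tag{6.2}$$

In $\mathbb Q[x]$, the greatest common divisor of $1-x^e$ and $(1-x)^2(1-\ell_1x)(1-\ell_2x)$ is $1-x$. Take a Bézout identity, clear denominators and homogenize. This gives integers $M\ge1$ and $m\ge0$ such that $Ma^m(a-b)$ is a $\mathbb Z[a,b]$-linear combination of $a^e-b^e$ and $(a-b)^2(a-\ell_1b)(a-\ell_2b)$. By (6.1) and (6.2),
$$M\,h(\mathbb L)\,a^m(a-b)=0.\qquad∎$$

## 7. Proof of Theorem A

It remains to detect these torsion classes. For a finitely generated torsion-free module $M$ over a Dedekind domain $R$, let $\mathrm{st}(M)\in\mathrm{Cl}(R)$ be its Steinitz class, the class of its top exterior power. It is additive on direct sums. We write class groups additively. Multiplication by a monic integer polynomial is injective on $\mathrm{Cl}(R)[t^{\pm1}]$, so it preserves the orders of elements.

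### 7.1. A Hodge-theoretic invariant

Let $V$ be a torsion-free integral Hodge structure of weight $\nu\ge0$, with an action of a ring of integers $\mathcal O$. For a smooth projective complex variety $X$ put
$$\mathrm{St}_V(X)=\sum_j\mathrm{st}\,\mathrm{Hom}_{\mathrm{HS}}\big(V(-j),\,H^{\nu+2j}(X,\mathbb Z)/\mathrm{torsion}\big)\,t^j\ \in\mathrm{Cl}(\mathcal O)[t^{\pm1}].$$

For a blowup, $H^*(\widetilde X)\oplus H^*(Z)\cong H^*(X)\oplus H^*(D)$ as graded integral Hodge structures. By Bittner's theorem $\mathrm{St}_V$ is additive on $K_0(\mathrm{Var}_{\mathbb C})$. The Künneth formula for $X\times\mathbb P^1$ gives $\mathrm{St}_V(\mathbb Lx)=t\,\mathrm{St}_V(x)$. So $\mathrm{St}_V$ extends to $\mathcal M_{\mathbb C}$.

By resolution of singularities, $\mathrm{St}_V$ sends $F_d$ to Laurent polynomials of degree at most $d$. It therefore vanishes on the kernel of $\mathcal M_{\mathbb C}\to\widehat{\mathcal M}_{\mathbb C}$.

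**The explicit example.** The ring $\mathcal O=\mathbb Z[\sqrt{-5}]$ has class number two. We have $(1+\sqrt{-5})=\mathfrak p_2\mathfrak p_3$, with non-principal factors of norms $2$ and $3$. Let $E=\mathbb C/\mathcal O$, and let $C_6$ be the kernel of $1+\sqrt{-5}$. Then $E/C_6\cong E$ and $E/C_2\cong E/C_3\cong E'$. Theorem B(1) becomes
$$2\,\mathbb L(\mathbb L-1)^2([E]-[E'])=0.$$
Take $V=H^1(E,\mathbb Z)$. Since $\mathrm{Hom}(E',E)\cong\mathfrak p_2$,
$$\mathrm{St}_V\big(\mathbb L(\mathbb L-1)^2([E]-[E'])\big)=t(t-1)^2[\mathfrak p_2]\ne0.$$
So the element has order exactly two.

### 7.2. Torsion classes over $\mathbb Q$

Fix $n\ge2$. By a theorem of Nagell (see [Ya]), some imaginary quadratic field has an ideal class $[\mathfrak a]$ of order $n$. Let $\mathcal O$ be its ring of integers. Choose an elliptic curve $E$ with endomorphism ring $\mathcal O$, defined together with its endomorphisms over a Galois number field $K\subset\mathbb C$.

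We will regard $K$-varieties as $\mathbb Q$-varieties. An auxiliary curve prevents cancellation between Galois conjugates. Choose a rational prime that splits completely in $K$, and a prime $\mathfrak P$ above it. Choose an elliptic curve $Z/K$ whose $j$-invariant has a pole at $\mathfrak P$ and is integral at the other conjugates of $\mathfrak P$.

Then $Z$ has potentially multiplicative reduction at $\mathfrak P$. For $1\ne\sigma\in\mathrm{Gal}(K/\mathbb Q)$, the conjugate $Z^\sigma$ has potentially good reduction there. So over $\mathbb C$, the curve $Z$ has no complex multiplication and is not isogenous to any such $Z^\sigma$.

Take $m$ and $h$ from Proposition 6.1 for $E$ and $\mathfrak a$. In $K_0(\mathrm{Var}_{\mathbb Q})$ put
$$y=[E^m\times E_{\mathfrak a}\times Z]-[E^{m+1}\times Z],\qquad x=h(\mathbb L)\,y,$$
with products taken over $K$. The forgetful map from $K$-varieties to $\mathbb Q$-varieties is additive and commutes with $\mathbb L$. So $x$ has finite order.

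Let $V=H^1(E,\mathbb Z)\otimes H^1(Z,\mathbb Z)$, and let $Y$ be $E^m\times E_{\mathfrak a}$ or $E^{m+1}$. The base change of $Y\times Z$ from $\mathbb Q$ to $\mathbb C$ is $\bigsqcup_\sigma Y^\sigma\times Z^\sigma$.

The Hodge group of a product of pairwise non-isogenous elliptic curves is the product of their Hodge groups [Im]. So every morphism of Hodge structures $V\to H^2(Y^\sigma\times Z^\sigma)$ commutes with the factor $\mathrm{SL}(H^1(Z))$. This factor acts trivially on the cohomology of $E$ and $Y^\sigma$, and on that of $Z^\sigma$ when $\sigma\ne1$. Hence there are no nonzero morphisms when $\sigma\ne1$. For $\sigma=1$, the Künneth formula and Schur's lemma give
$$\mathrm{Hom}_{\mathrm{HS}}\big(V,H^2(Y\times Z,\mathbb Z)\big)=\mathrm{Hom}_{\mathrm{HS}}\big(H^1(E,\mathbb Z),H^1(Y,\mathbb Z)\big)=\mathrm{Hom}(Y,E).$$
This module is $\mathcal O^m\oplus\mathfrak a$ in the first case and $\mathcal O^{m+1}$ in the second.

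Thus the coefficient of $t^0$ in $\mathrm{St}_V(y_{\mathbb C})$ is $[\mathfrak a]$. It follows that $\mathrm{St}_V(x_{\mathbb C})=h(t)\,\mathrm{St}_V(y_{\mathbb C})$ has order divisible by $n$.

### 7.3. Torsion classes over $\mathbb F_p$

**Lemma 7.1.** *Let $p$ be a prime and $n\ge2$. There are an integer $f$ prime to $n$ and an abelian variety $A$ over $\mathbb F_{p^f}$ with the following properties. The ring $\mathcal O=\mathrm{End}(A)$ is the ring of integers of a number field of degree $2\dim A$. It is also the geometric endomorphism ring of $A$. The group $\mathrm{Cl}(\mathcal O[1/p])$ has an element of order $n$.*

*Proof.* Choose three distinct primes congruent to $1$ modulo $2n$ and different from $p$. Let $L$ be the compositum of the real cyclic fields of degree $n$ with these conductors. Then $\mathrm{Gal}(L/\mathbb Q)=(\mathbb Z/n)^3$, and the nontrivial inertia groups are the coordinate axes. Let $\Delta\cong(\mathbb Z/n)^2$ be the subgroup of elements with coordinate sum zero, and put $F_0=L^\Delta$. The inertia groups meet $\Delta$ trivially, so $L/F_0$ is unramified.

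Choose a totally positive algebraic integer $\beta\equiv1\pmod p$ that generates $F_0$. For example, take $1+p(\beta_0+M)$, with $\beta_0$ an integral generator and $M$ a large integer. Let $q=p^f$ with $f$ large and prime to $n$, and let $\pi$ be a root of $X^2-\beta X+q$. Then $\pi$ is a Weil $q$-number, and $F=\mathbb Q(\pi)$ is a totally imaginary quadratic extension of $F_0$.

At each place $v\mid p$, the element $\pi+q/\pi=\beta$ is a unit, so $v(\pi)\in\{0,v(q)\}$. By Honda–Tate theory [Ta2], $\pi$ corresponds to a simple abelian variety $A/\mathbb F_q$. The local invariants $[F_v:\mathbb Q_p]\,v(\pi)/v(q)$ of its endomorphism algebra are integers. Hence $\mathrm{End}(A)\otimes\mathbb Q=F$ and $2\dim A=[F:\mathbb Q]$. After an isogeny, $\mathrm{End}(A)$ is the ring of integers $\mathcal O$ of $F$.

As $q\to\infty$, every complex conjugate of $\pi$, divided by $\sqrt q$, approaches $\pm\sqrt{-1}$. So ratios of conjugates approach $\pm1$. These ratios have degree at most $4n^2$, and there are only finitely many roots of unity of such degree. For large $q$, therefore, a ratio of distinct conjugates that is a root of unity must equal $-1$. This would make two conjugates of $\beta$ opposite, which is impossible since $\beta$ is totally positive. Thus every power of Frobenius has distinct eigenvalues. By Tate's theorem [Ta1], $A$ acquires no new endomorphisms over any extension field.

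Since $L$ is totally real, $L\cap F=F_0$. So $LF/F$ is unramified with group $\Delta$, and class field theory gives a surjection $\mathrm{Cl}(\mathcal O)\to\Delta$. The primes above $p$ map into the cyclic group generated by the Frobenius of $p$ in $\mathrm{Gal}(L/\mathbb Q)$. A quotient of $(\mathbb Z/n)^2$ by a cyclic subgroup surjects onto $\mathbb Z/n$. Hence $\mathrm{Cl}(\mathcal O[1/p])$ surjects onto $\mathbb Z/n$. ∎

Fix such an $A$, and an ideal $\mathfrak a\subset\mathcal O$ whose class in $\mathrm{Cl}(\mathcal O[1/p])$ has order $n$. Let $k$ be any field of characteristic $p$, and embed $\mathbb F_{p^f}$ in $\bar k$.

In place of Bittner's theorem we use the Gillet–Soulé measure with $p$ inverted. This is a group homomorphism
$$K_0(\mathrm{Var}_{\bar k})\to K_0\big(\mathrm{Chow}^{\mathrm{eff}}(\bar k,\mathbb Z[1/p])\big)\tag{7.1}$$
that sends a smooth projective variety to its motive. The target is the Grothendieck group with respect to direct sums. The measure exists without resolution of singularities. Kelly [Ke, Ch. 5] shows that motives with compact support lie in $DM^{\mathrm{eff}}_{gm}[1/p]$ and satisfy localization. Bondarko [Bon] identifies the Grothendieck group of that category with the target of (7.1).

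Let $\hat A$ be the dual of $A_{\bar k}$. For a smooth projective $X$ over $\bar k$, consider the group of codimension $j+1$ cycles on $X\times\hat A$ modulo numerical equivalence, tensored with $\mathbb Z[1/p]$. It is a finitely generated torsion-free $\mathbb Z[1/p]$-module. Let $\Phi_j(X)$ be the submodule on which $(1\times[2])^*$ acts as multiplication by $2$.

The operators $(1\times\hat\alpha)^*$, for $\alpha\in\mathcal O$, make $\Phi_j(X)$ an $\mathcal O[1/p]$-module. Only additivity in $\alpha$ needs proof. In $\ell$-adic cohomology, $(1\times[2])^*$ acts on $H^*(X)\otimes H^i(\hat A)$ by $2^i$. Apply a rational polynomial in this operator with value $1$ at $2$ and value $0$ at the other eigenvalues. This shows that each element of $\Phi_j(X)$ is represented by a rational cycle with class in $H^*(X)\otimes H^1(\hat A)$. On that space pullback is additive in $\alpha$, and homological equivalence implies numerical equivalence.

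Correspondences act on the factor $X$ and commute with $\mathcal O$. So $\Phi_j$ is an additive functor on effective Chow motives. By (7.1), the formula
$$\mathrm{St}_A(X)=\sum_j\mathrm{st}\,\Phi_j(X)\,t^j$$
defines a homomorphism $K_0(\mathrm{Var}_{\bar k})\to\mathrm{Cl}(\mathcal O[1/p])[t^{\pm1}]$.

We have $\Phi_j(X\times\mathbb P^1)=\Phi_j(X)\oplus\Phi_{j-1}(X)$. Hence $\mathrm{St}_A(\mathbb Lu)=t\,\mathrm{St}_A(u)$ for every $u$ in the subring spanned by smooth projective varieties. For an abelian variety $Y$,
$$\mathrm{NS}(Y\times\hat A)=\mathrm{NS}(Y)\oplus\mathrm{Hom}(Y,A_{\bar k})\oplus\mathrm{NS}(\hat A),$$
and $(1\times[2])^*$ acts on the three summands by $1$, $2$ and $4$. Therefore
$$\Phi_0(Y)=\mathrm{Hom}(Y,A_{\bar k})[1/p].$$

Take $m$ and $h$ from Proposition 6.1. In $K_0(\mathrm{Var}_{\mathbb F_p})$ put
$$y=[A^m\times A_{\mathfrak a}]-[A^{m+1}],\qquad x=h(\mathbb L)\,y,$$
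with products taken over $\mathbb F_{p^f}$. Then $x$ has finite order.

Over $\bar k$, each of the two varieties becomes the disjoint union of its $f$ Frobenius twists. Relative Frobenius is an isogeny of $p$-power degree, so the twists have isomorphic $\Phi_0$. Thus the coefficient of $t^0$ in $\mathrm{St}_A(y_{\bar k})$ is $f[\mathfrak a]$, which has order $n$. It follows that $\mathrm{St}_A(x_{\bar k})$ has order divisible by $n$.

### 7.4. Conclusion

Let $k$ be any field, and let $n\ge2$ and $\rho\ge1$. Let $x$ be the torsion class over the prime field constructed in §7.2 or §7.3, and let $\mathrm{St}$ be the corresponding invariant. The order $n'$ of $\mathrm{St}(x)$ is divisible by $n$.

Choose $d$ so large that the Laurent polynomials $t^{id}\,\mathrm{St}(x)$ have pairwise disjoint supports. The elements $\mathbb L^{id}x$, for $0\le i<\rho$, generate a finite group $T$, and
$$\mathrm{St}(T)\cong(\mathbb Z/n')^\rho .$$

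Let $R$ be one of the rings in Theorem A. We claim that $\mathrm{St}$ vanishes on the kernel of $T\to R$. In characteristic zero, an element of this kernel dies in $\widehat{\mathcal M}_k$. By the Lefschetz principle it dies in $\widehat{\mathcal M}_{\mathbb C}$, so §7.1 applies. In characteristic $p$, it dies in $K_0(\mathrm{Stck}_k)$. It is then killed in $K_0(\mathrm{Var}_k)$ by a monic polynomial in $\mathbb L$, so its invariant vanishes.

Thus the image of $T$ in $R$ is a finite abelian group with quotient $(\mathbb Z/n')^\rho$. Every quotient of a finite abelian group is isomorphic to a subgroup of it. So $R$ contains $(\mathbb Z/n)^\rho$. Since $n$ and $\rho$ were arbitrary, Theorem A follows. ∎
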